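# Two-sided area vectors, chip firing, and Hilbert schemes of plane curve singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Hilb-vs-Quot conjecture of Kivinen and Trinh, with its refinement by flags, for every Newton nondegenerate plane curve singularity. It follows that the Oblomkov–Rasmussen–Shende conjecture holds for all torus knots and torus links. One special case expresses the $q,t$-Catalan number as a sum over the divisor classes of a complete graph, weighted by Baker–Norine ranks. The main tool is a two-sided Cauchy identity that holds when the Hecke parameter equals $qt$.

## 1. Introduction

Backman, Charbonneau, Loehr, Mullins, O'Connor and Warrington [1] obtain $k$-skeletal paths by letting a cycling operator push a Dyck path across the diagonal. They show that cycling preserves dinv, and they ask what the resulting objects reveal about $q,t$-Catalan numbers. We show that the full cycling orbits carry a second formula for these numbers, and that this formula is one case of a conjecture about singular curves.

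We describe that case first. Call $a\in\mathbb Z^n$ a *cyclic area vector* if:

- (V1) $a_{i+1}\le a_i+1$ for $1\le i<n$.
- (V2) $a_1\le a_n+2$.

Put $a^+=\sum_i\max(a_i,0)$ and $a^-=\sum_i\max(-a_i,0)$. Let $\operatorname{dinv}(a)$ count the pairs $i<j$ with $a_i-a_j\in\{0,1\}$. The *Dyck vectors* are those with $a_1=0=a^-$, and $\mathrm{Cat}_n(q,t)$ is the sum of $q^{a^+}t^{\operatorname{dinv}(a)}$ over Dyck vectors [12]. Theorem 13 says that

$$\sum_{a\text{ cyclic}}(qt)^{\operatorname{dinv}(a)}q^{a^+}t^{a^-}=\frac{1-qt}{(1-q)(1-t)}\,\mathrm{Cat}_n(q,t).\tag{1}$$

The left side counts ideals in the local ring of the curve $y^n=x^{n+1}$. Our main result, Theorem 1, proves the corresponding identity for all Newton nondegenerate curves, at the level of symmetric functions.

Section 2 states Theorem 1 and deduces the two conjectures. Section 3 converts the relevant counts into traces of Hecke operators, and Section 4 evaluates these traces. Section 5 returns to area vectors. The next two subsections give context.

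### 1.1. Motivation from Chip Firing

The *cycling operator* of [1] is $C(a)=(a_2,\dots,a_n,a_1-1)$. Every divisor class $D$ on $K_{n+1}$ has a unique representative that is superstable away from the sink. Let $f_1\le\dots\le f_n$ be its sorted chip counts, and let $d$ be the count at the sink. Then $a_i=i-1-f_i$ is a Dyck vector.

Put $b=C^{d+1}(a)$. Cori and Le Borgne [8] proved that the Baker–Norine rank satisfies $r(D)+1=b^-$. The Riemann–Roch theorem [3] then gives $r(K-D)+1=b^+$. So (1) reads

$$\sum_{D\in\operatorname{Pic}(K_{n+1})/\mathfrak S_n}(qt)^{\operatorname{dinv}(D)}q^{r(K-D)+1}t^{r(D)+1}=\frac{1-qt}{(1-q)(1-t)}\,\mathrm{Cat}_n(q,t).$$

In this form, exchanging $q$ and $t$ corresponds to Riemann–Roch duality. The sum without the factor $(qt)^{\operatorname{dinv}}$ was studied in [8]. Bijective proofs of the symmetry of $\mathrm{Cat}_n(q,t)$ appear in [2, 14].

### 1.2. Motivation from Plane Curves and Knot Homology

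Oblomkov, Rasmussen and Shende [23] conjectured that the Hilbert schemes of a plane curve singularity determine the Khovanov–Rozansky homology of its link. Maulik [20] proved the specialization to Euler characteristics.

For torus links the homology is known [15, 21], and it is given by sums over Dyck paths. Those sums count submodules of the *normalization* of the local ring, whereas the conjecture concerns *ideals*. Kivinen and Trinh [18] isolated this gap as their Hilb-vs-Quot conjecture, which extends a conjecture of Cherednik [7]. They proved it for $y^3=x^m$ with $3\nmid m$, and the case $y^2=x^m$ is elementary. Filtrations on Cherednik algebra modules give another approach to torus links [6, 11, 24], which we do not use. To our knowledge, the cases proved here were open in general. We do not treat germs that are degenerate in every coordinate system.

Several ingredients come from earlier work.

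- The one-sided kernel in Section 4 is a form of the Cauchy identity used by Blasiak, Haiman, Morse, Pun and Seelinger [5]. The Quot half of Theorem 1 is a version of the rational shuffle theorem.
- Obtaining commutators from a skein relation on the torus is an idea of Morton and Samuelson [22]; see also [9].
- Lemma 9 is a variant of the paving argument of Goresky, Kottwitz and MacPherson [10].

The new ingredient is the two-sided kernel. It shows that two different Hecke parameters, $qt$ and $t$, lead to the same shuffle product.

## 2. Hilbert and Quot Series

### 2.1. Definitions and Main Result

Let $\mathbb F$ be a field. We call $f\in\mathbb F[[x,y]]$ *nondegenerate* if $f=f_1\cdots f_k$, where

$$f_j=y^{n_j}-c_jx^{m_j}+(\text{terms }x^\alpha y^\beta\text{ with }\alpha/m_j+\beta/n_j>1)$$

and these conditions hold:

- (N1) $n_j$ and $m_j$ are coprime positive integers, and $c_j\ne0$.
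- (N2) If $i\ne j$ and $(n_i,m_i)=(n_j,m_j)$, then $c_i\ne c_j$.

Over $\mathbb C$ these are, up to units, the Newton nondegenerate germs containing neither axis. They include $y^n-x^m$ for all $n,m\geq 1$.

Write $v_j=(n_j,m_j)$, $n=\sum n_j$ and $m=\sum m_j$. Number the branches so that the slopes $r_j=m_j/n_j$ weakly decrease. Let $R=\mathbb F[[x,y]]/(f)$, and let $S=\prod_j\mathbb F[[\tau_j]]$ be its normalization. Then

$$\delta=\dim S/R=\sum_j\tfrac12(n_j-1)(m_j-1)+\sum_{i<j}\min(n_im_j,n_jm_i).\tag{2}$$

Now let $\mathbb F$ be finite with $L$ elements, and put $\mathcal O=\mathbb F[[x]]$. For a finite $\mathcal O$-module $N$, let $\operatorname{Spr}(N)$ be the symmetric function such that $\langle\operatorname{Spr}(N),h_\lambda\rangle$ counts chains of submodules from $0$ to $N$ with successive quotients of lengths $\lambda_1,\lambda_2,\dots$. By the standard description of the Hall algebra [19, Ch. III],

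$$\langle\operatorname{Spr}(N),e_rh_{\dim N-r}\rangle=L^{\binom r2}\,\#\{N':xN\subseteq N'\subseteq N,\ \dim N/N'=r\}.\tag{3}$$

Define

$$\mathrm{Hilb}(u)=\sum_{I\subseteq R}u^{\dim R/I}\operatorname{Spr}(I/yI),\qquad \mathrm{Quot}(u)=\sum_{\Lambda\subseteq S}u^{\dim S/\Lambda}\operatorname{Spr}(\Lambda/y\Lambda).$$

Both sums range over $R$-submodules of finite codimension. Pairing with $h_m$ forgets the flags.

We next define the answer. Put

$$M=(1-q)(1-t),\qquad \theta(z)=\frac{(1-z)(1-qtz)}{(1-qz)(1-tz)}.$$

We work with power series in $q,t$ whose coefficients are Laurent polynomials in variables $z_i$, and we write CT for the constant term in those variables. For series $G$ and $G'$ in $n'$ and $n''$ variables, set

$$G*G'=G(z_1,\dots,z_{n'})\,G'(z_{n'+1},\dots,z_{n'+n''})\prod_{i\le n'<j}\theta(z_i/z_j).$$

Let $P_{(1,b)}=z_1^b$ for $b\ge0$. Any other pair $v$ of coprime positive integers is uniquely $v'+v''$, where $v'=(n',m')$ and $v''=(n'',m'')$ satisfy $n',n''\ge1$ and $m'n''-m''n'=1$. Put

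$$P_v=(P_{v'}*P_{v''}-P_{v''}*P_{v'})/M.$$

Define a symmetric function $\Psi(q,t)$ of degree $m$ by

$$\langle\Psi,g\rangle=\mathrm{CT}\big[g(z_1^{-1},\dots,z_n^{-1})\,P_{v_1}*\cdots*P_{v_k}\big].$$

Only finitely many powers of each $z_i/z_j$ contribute, so the coefficients of $\Psi$ lie in $\mathbb Z[q,t][M^{-1}]$. The definition is symmetric in $q$ and $t$.

In terms of the operators $Q_v$ of [4], which obey the same recursion, $\Psi=(-1)^m\omega(Q_{v_1}\cdots Q_{v_k}1)$. For example, $k=1$ and $v_1=(m+1,m)$ give $\omega\nabla e_m$, the sign-twisted character of the diagonal harmonics.

**Theorem 1.** *For every nondegenerate $f$ over a field with $L$ elements,*

$$\mathrm{Hilb}(u)=\frac{(Lu)^\delta\,\Psi\big(u,(Lu)^{-1}\big)}{(1-u)^k},\qquad \mathrm{Quot}(u)=\frac{L^\delta\,\Psi\big(u,L^{-1}\big)}{(1-u)^k}.$$

The proof occupies Sections 2.2 through 4.3. We first record the consequences over $\mathbb C$. There we replace each point count by the virtual weight polynomial, normalized so that the affine line has weight polynomial $L$.

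**Corollary 2** (Hilb-vs-Quot). *Theorem 1 holds for every nondegenerate $f$ over $\mathbb C$. In particular, $\mathrm{Hilb}(u)$ is obtained from $\mathrm{Quot}(u)$ by the substitution $L\mapsto Lu$.*

*Proof.* Fix a power of $u$ and a partition $\lambda$. The corresponding varieties of submodules with flags depend only on finite jets of $f$ and of the parametrizations of its branches. So they are defined over a finitely generated ring in which the $c_j$, and the differences in (N2), are units.

Theorem 1 counts the points of every specialization to a finite field by a single rational function of $L$. This function takes integer values at infinitely many integers, so it is a polynomial. By Katz's theorem [16], such a counting polynomial equals the weight polynomial. ∎

Let $H^{l,r}$ be the variety of pairs of ideals $I\supseteq J\supseteq(x,y)I$ in $R$ with $\dim R/I=l$ and $\dim I/J=r$. Let $\mathfrak w$ denote the weight polynomial with $L=T^2$. The conjecture of [23] states that

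$$\sum_{l,r}Q^{2l}A^{2r}T^{r^2}\,\mathfrak w(H^{l,r})\tag{4}$$

is the Poincaré series of the unreduced Khovanov–Rozansky homology of the link of $f$. Here we shift the gradings so that the term of lowest degree in $A$ and $Q$ is $1$.

**Corollary 3.** *The Oblomkov–Rasmussen–Shende conjecture holds for $y^n=x^m$ for all $n,m\ge1$.*

*Proof.* Put $q=Q^2$ and $t=(QT)^{-2}$. By (3) and Corollary 2, the series (4) equals

$$\frac{t^{-\delta}}{(1-q)^k}\sum_r(A^2T)^r\langle\Psi(q,t),e_rh_{m-r}\rangle.$$

In this case $k=\gcd(n,m)$ and $\Psi=\pm\omega(Q_v^k1)$ with $v=(n/k,m/k)$. Up to the normalizing monomial, the displayed expression is the Poincaré series of the torus link $T(n,m)$. For $k=1$ this is Mellit's theorem [21]. In general it is the computation of Hogancamp and Mellit [15], together with the conjecture of Wilson [25] proved by Kim and Oh [17]. ∎

**Example 4.** We have $\theta(z)=1-Mz-M(q+t)z^2-\cdots$. For the cusp, $P_{(2,3)}=(z^2*z-z*z^2)/M$, so $\langle\Psi,h_3\rangle=q+t$. Without flags, Theorem 1 gives $(1+Lu^2)/(1-u)$ for ideals and $(1+Lu)/(1-u)$ for submodules of $S$. For the tacnode, $\langle\Psi,h_4\rangle=1-M-M(q+t)$, and ideals are counted by

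$$(1-u+Lu^2-Lu^3+L^2u^4)/(1-u)^2.$$

### 2.2. Sums over Lattices

Let $V=\prod_j\mathbb F((\tau_j))$, a vector space of dimension $n$ over $\mathbb F((x))$. A *lattice* is a free $\mathcal O$-submodule of $V$ of rank $n$. For a lattice $\Lambda$, put $\Lambda^+=\dim S/(S\cap\Lambda)$ and $\Lambda^-=\dim\Lambda/(S\cap\Lambda)$.

We treat two cases in parallel, each with a parameter $s$ and a weight $\varphi$:

- **Case H:** $s=qt$, and $\varphi(\Lambda)=q^{\Lambda^+}t^{\Lambda^-}$.
- **Case Q:** $s=t$, and $\varphi(\Lambda)=q^{\Lambda^+}$ if $\Lambda^-=0$, while $\varphi(\Lambda)=0$ otherwise.

**Proposition 5.** *Choose $q,t\in(0,1)$ with $s=1/L$. Let $Z=\sum\varphi(\Lambda)\operatorname{Spr}(\Lambda/y\Lambda)$, summed over lattices with $y\Lambda\subseteq\Lambda$. In Case Q, $Z=\mathrm{Quot}(q)$. In Case H,*

$$Z=t^{-\delta}\Big(\frac{1-s}{1-q}\Big)^k\,\mathrm{Hilb}(t).$$

*Proof.* Case Q is the definition. In Case H all monomial coefficients are nonnegative, so we may rearrange sums freely.

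Put $d(\Lambda)=\Lambda^+-\Lambda^-$, and give $S$ Haar measure $1$. Then $\varphi(\Lambda)=t^{-d(\Lambda)}\operatorname{vol}(S\cap\Lambda)$, so

$$Z=\int_S\ \sum_{\Lambda\ni\xi}t^{-d(\Lambda)}\operatorname{Spr}(\Lambda/y\Lambda)\,d\xi.$$

The elements $\xi$ with valuations $(b_1,\dots,b_k)$ form a set of measure $(1-s)^ks^{\sum b_j}$. For such $\xi$, write $\Lambda=\xi\Lambda'$. Then $\Lambda'\supseteq R$, and $d(\Lambda)=\sum b_j+\delta-\dim\Lambda'/R$. Summing over the $b_j$ and using $s/t=q$, we get

$$Z=t^{-\delta}\Big(\frac{1-s}{1-q}\Big)^k\sum_{\Lambda'\supseteq R}t^{\dim\Lambda'/R}\operatorname{Spr}(\Lambda'/y\Lambda').$$

Since $R=\mathcal O[y]$, we have $\operatorname{Hom}_{\mathcal O}(R,\mathcal O)\cong R$. Taking $\mathcal O$-duals is therefore a bijection from the modules $\Lambda'\supseteq R$ to the ideals $I$ of finite codimension, with $\dim R/I=\dim\Lambda'/R$. It transposes the matrix of $y$, so $I/yI\cong\Lambda'/y\Lambda'$ as $\mathcal O$-modules. ∎

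## 3. Hecke Operators

### 3.1. Measures on Lattices

Choose small generic numbers $\varepsilon_j>0$. Define the *level* of $(\xi_1,\dots,\xi_k)\in V$ to be $\min_j(\operatorname{val}(\xi_j)/n_j+\varepsilon_j)$. The vectors $\tau_j^c$ with $0\le c<n_j$ form a basis of $V$, with distinct levels in $(0,1)$. List them by increasing level as $\mathbf e_1,\dots,\mathbf e_n$. Multiplication by $y$ adds $r_j$ to the level on the $j$-th factor.

Let $E_{\ge r}$ and $E_{>r}$ be the sets of $\mathbb F((x))$-linear endomorphisms that raise levels by at least $r$ and by more than $r$, respectively. Put $U=1+E_{>0}$. Each $U$-orbit of lattices contains exactly one lattice $\Lambda_a=\bigoplus_i x^{a_i}\mathcal O\mathbf e_i$ with $a\in\mathbb Z^n$. We have $\Lambda_0=S$, and $\Lambda^\pm=a^\pm$ on the orbit of $\Lambda_a$. Write $\varphi(a)=\varphi(\Lambda_a)$.

Let $\mu_a$ be the uniform probability measure on this orbit. For $\gamma\in GL(V)$, define $A_\gamma\mu=\int_U\alpha\gamma\mu\,d\alpha$. Let $\sigma_i$ be this operator for the transposition of $\mathbf e_i$ and $\mathbf e_{i+1}$. Let $\pi$ be this operator for the map sending $\mathbf e_i\mapsto\mathbf e_{i+1}$ for $i<n$ and $\mathbf e_n\mapsto x\mathbf e_1$.

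Write $a^{(i)}$ for $a$ with entries $i$ and $i+1$ exchanged. With $s=1/L$,

$$\pi\mu_a=\mu_{(a_n+1,a_1,\dots,a_{n-1})},\qquad
\sigma_i\mu_a=\begin{cases}\mu_{a^{(i)}},&a_i\ge a_{i+1},\\ s\mu_{a^{(i)}}+(1-s)\mu_a,&a_i<a_{i+1}.\end{cases}\tag{5}$$

We use the standard theory of the Iwahori–Hecke algebra [13]. These operators satisfy the affine braid relations and

$$\sigma_i-s\sigma_i^{-1}=1-s.\tag{6}$$

Moreover, if $\gamma$ lies in the Iwahori double coset of an affine permutation, then $A_\gamma$ is the product of the operators in any reduced word for that permutation.

From now on $s$ is an indeterminate unless we specialize it. Thus (5) defines operators on the free $\mathbb Z[s^{\pm1}]$-module $\mathcal M_n$ with basis $\{\mu_a\}$.

### 3.2. Diagrams

A *diagram* consists of $n$ strands on the cylinder $(\mathbb R/\mathbb Z)\times[0,1]$, each moving weakly forward around the circle as time increases. Crossings are double points, each with a chosen upper strand. The strands occupy the same set of nonzero positions at times $0$ and $1$.

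At any time, number the strands in order starting from position $0$. Reading the diagram in time order, apply:

- $\pi$ when a strand passes position $0$;
- $\sigma_i$ when strand $i$ overtakes strand $i+1$ and passes over it;
- $s\sigma_i^{-1}$ when it overtakes and passes under.

Call the resulting operator $[D]$. The *degree* of $D$ is the number of factors $\pi$. If $D$ has $c$ crossings, then $s^{-c/2}[D]$ depends only on the braid that $D$ represents in the thickened cylinder.

For a coprime pair $v=(n,m)$, the *straight diagram* $D_v$ has $n$ equally spaced strands moving at speed $m/n$. It has no crossings, so $[D_v]=\pi^m$. Generic translates of $D_{(n',m')}$ and $D_{(n'',m'')}$ cross each other $|m'n''-m''n'|$ times.

Let $D_f$ be the union of $D_{v_1},\dots,D_{v_k}$, with strands starting at the levels of the $\mathbf e_i$, and with $D_{v_i}$ lying over $D_{v_j}$ for $i<j$. At each crossing the faster strand is on top. Two strands cross at most once in the universal cover, so $D_f$ spells a reduced word for the affine permutation that $y$ induces on levels. Hence

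$$A_y=[D_f]\quad\text{at }s=1/L.\tag{7}$$

### 3.3. Laurent Polynomials

Define

$$z_i=(s\sigma_{i-1}^{-1})\cdots(s\sigma_1^{-1})\,\pi\,\sigma_{n-1}\cdots\sigma_i.$$

In the diagram of $z_i$, strand $i$ circles the cylinder once, over the later strands and under the earlier ones. These are Bernstein's commuting elements [13]. They satisfy $\sigma_iz_{i+1}\sigma_i=sz_i$, and $\sigma_i$ commutes with the other $z_j$.

Since $\sigma_i\mu_0=\mu_0$, the map $G\mapsto G(z)\mu_0$ intertwines $\sigma_i$ with the operator

$$\sigma_iG=G+\frac{z_{i+1}-sz_i}{z_{i+1}-z_i}\,(G^{(i)}-G),\tag{8}$$

where $G^{(i)}$ is $G$ with $z_i$ and $z_{i+1}$ exchanged.

**Lemma 6.** *This map identifies $\mathbb Z[s^{\pm1}][z_1^{\pm1},\dots,z_n^{\pm1}]$ with $\mathcal M_n$. There is a $\mathbb Z[s]$-basis $\{\nu_a\}$ of $\mathbb Z[s][z_1^{\pm1},\dots,z_n^{\pm1}]$ such that:*

- *$\nu_a$ is a power of $s$ times $\mu_a$;*
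- *$\nu_a=z^a$ when $a$ is weakly decreasing;*
- *$\nu_{a^{(i)}}=\sigma_i\nu_a$ when $a_i>a_{i+1}$.*

*Proof.* The product $z_1\cdots z_r$ is $s^{\binom r2}$ times the diagram in which the first $r$ strands circle together over the others. By (5), it sends $\mu_a$ to $s^{\binom r2}\mu_{a+(1^r,0^{n-r})}$ when $a$ is weakly decreasing. So $z^a\mu_0$ is a power of $s$ times $\mu_a$ for such $a$.

Define the remaining $\nu_a$ by applying (8) along a shortest sequence of exchanges. By (5), each maps to a power of $s$ times $\mu_a$. By (8) and induction, $\nu_a$ equals $z^a$ plus a $\mathbb Z[s]$-combination of lower monomials $z^b$. Here lower means that $b$ is a rearrangement of $a$ with fewer pairs $i<j$ such that $b_i<b_j$, or that the sorted $b$ is strictly dominated by the sorted $a$. This unitriangularity proves the lemma. ∎

We can therefore regard $\mathcal M_{n'+n''}$ as $\mathcal M_{n'}\otimes\mathcal M_{n''}$, by splitting the variables.

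**Lemma 7.** *Suppose $D$ consists of a diagram $D'$ lying entirely over a diagram $D''$. Let these have $n',n''$ strands and degrees $m',m''$, and let them cross each other $c$ times. Then $[D]$ is conjugate, by a product of operators $\sigma_i^{\pm1}$, to*

$$s^{(c-n'm''-n''m')/2}\,[D']\otimes[D''].$$

*Proof.* Slide the endpoints of $D'$ within $(0,1)$, over those of $D''$, until they come first. This conjugates the braid by a braid that does not pass position $0$.

The $n$-strand braid group is generated by $T_i=s^{-1/2}\sigma_i$ and $X_i=s^{-(n-1)/2}z_i$. Placing one braid over another sends the generators of the upper braid to $T_i,X_i$, and those of the lower braid to $T_{n'+i},X_{n'+i}$. The normalization of $X_i$ depends on the number of strands. So each unit of degree in $D'$ gains a factor $s^{-n''/2}$, and each unit in $D''$ gains $s^{-n'/2}$. The mutual crossings contribute $s^{c/2}$. ∎

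For a symmetric function $g$, let $\Theta_g$ send the point mass at a lattice $\Lambda'$ to the measure with mass $\langle\operatorname{Spr}(\Lambda/\Lambda'),g\rangle$ at each $\Lambda\supseteq\Lambda'$. The next lemma fixes our normalization of the Satake isomorphism.

**Lemma 8.** *At $s=1/L$, $\Theta_g$ is multiplication by $g(z_1^{-1},\dots,z_n^{-1})$.*

*Proof.* The map $g\mapsto\Theta_g$ is multiplicative, so we may take $g=e_r$. Both operators commute with $\pi$ and the $\sigma_i$, so it suffices to compare them on $\mu_0$.

Both results are fixed by every $\sigma_i$. Both lie in the span of the $\mu_a$ with $a$ a rearrangement of $(0^{n-r},(-1)^r)$. By (5), the fixed vectors in this span form a line.

Finally we compare total masses. The operator $z_i$ multiplies total mass by $s^{i-1}$. So the second result has mass $e_r(1,L,\dots,L^{n-1})=L^{\binom r2}\binom nr_L$. By (3), so does the first. ∎

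### 3.4. Equidistribution

**Lemma 9.** *Fix $a\in\mathbb Z^n$. Let $\alpha,\alpha_1,\alpha_2$ be independent uniform elements of $U$. Then the pairs $(\alpha\Lambda_a,\,y\alpha\Lambda_a)$ and $(\alpha_1\Lambda_a,\,y\alpha_2\Lambda_a)$ have the same distribution modulo the diagonal action of $U$.*

*Proof.* Let $H=U\cap y^{-1}Uy$, and let $N$ be the stabilizer of $\Lambda_a$ in $U$. Consider the map

$$H\times U\times N\to U\times U,\qquad(\eta,\alpha,\beta)\mapsto(\alpha_1,\alpha_2)=(y\eta y^{-1}\alpha,\ \eta\alpha\beta).$$

The pair $(\alpha_1\Lambda_a,y\alpha_2\Lambda_a)$ is the translate of $(\alpha\Lambda_a,y\alpha\Lambda_a)$ by $y\eta y^{-1}\in U$. So it suffices to show that this map carries Haar measure to Haar measure.

Filter $U$ by $U_r=1+E_{\ge r}$ for $r>0$. The jumps of this filtration are discrete, and $\operatorname{gr}_rE=E_{\ge r}/E_{>r}$ is central in $U/(1+E_{>r})$. Put $H_r=U_r\cap y^{-1}U_ry$ and $N_r=N\cap U_r$.

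Multiply the input by $(1+\eta',1+\alpha',1+\beta')\in H_r\times U_r\times N_r$. Modulo $1+E_{>r}$, this translates the output by

$$(y\eta'y^{-1}+\alpha',\ \eta'+\alpha'+\beta').$$

If these translations fill $(\operatorname{gr}_rE)^2$ for every $r$, then the output is uniform, by induction on $r$. So we must show that the elements $\eta'-y\eta'y^{-1}$ and $\beta'$ span $\operatorname{gr}_rE$.

Consider the block of maps from the $j$-th factor of $V$ to the $i$-th. Conjugation by $y$ shifts its filtration by $r_i-r_j$.

*Case 1: $r_i\ne r_j$.* One of $\eta'$ and $y\eta'y^{-1}$ lies strictly deeper than the other, and the shallower one can be arbitrary. So the whole block is reached.

*Case 2: $r_i=r_j$ and $i\neq j$.* Conjugation by $y$ acts on the graded block, and its $n_i$-th power is the scalar $c_i/c_j$. By (N2), $1$ is not an eigenvalue. So the whole block is reached.

*Case 3: $i=j$.* A nonzero graded block has a basis of $n_j$ elementary matrices, one for each source vector. By (N1), conjugation by $y$ permutes their lines in a single cycle. So the elements $\eta'-y\eta'y^{-1}$ span the block together with any one elementary matrix. Choose the one whose source is the generator $x^{a_c}\mathbf e_c$ of highest level in this factor. It preserves $\Lambda_a$, so it occurs as some $\beta'$. ∎

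**Proposition 10.** *Let $g$ be a symmetric function of degree $m$, and let $B=g(z^{-1})[D_f]$. Write $B_{aa}(s)$ for the coefficient of $\mu_a$ in $B\mu_a$. Then*

$$B_{aa}(1/L)=\sum_{\Lambda\in U\Lambda_a,\ y\Lambda\subseteq\Lambda}\langle\operatorname{Spr}(\Lambda/y\Lambda),g\rangle.$$

*Proof.* By Lemma 9, the sum on the right is unchanged if we replace $y\Lambda$ by $y\alpha_2\Lambda_a$ and average over $\alpha_2\in U$. The result is the mass that $\Theta_gA_y\mu_a$ assigns to the orbit $U\Lambda_a$. Now apply (7) and Lemma 8. ∎

## 4. Cauchy Kernels and Traces

### 4.1. The Two Kernels

In this section $q$ and $t$ are formal variables. Recall that $s=qt$ in Case H and $s=t$ in Case Q. Define

$$\kappa_n(z,w)=(1-s)^n\,\frac{\prod_{i<j}(1-sz_i/z_j)(1-w_i/w_j)}{\prod_{i\le j}(1-qz_i/w_j)(1-tw_i/z_j)}\qquad\text{(Case H)},$$

$$\kappa_n(z,w)=\frac{\prod_{i<j}(1-sqz_i/w_j)(1-w_i/w_j)}{\prod_{i\le j}(1-qz_i/w_j)\prod_{i<j}(1-sw_i/w_j)}\qquad\text{(Case Q)}.$$

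Expand these as power series in $q,t$, and put $(\mathcal KG)(z)=\mathrm{CT}_w\,\kappa_n(z,w)G(w)$.

**Theorem 11.** *In both cases, $\mathcal K$ commutes with every $\sigma_i$, and $\mathcal K\nu_a=\varphi(a)\nu_a$ for all $a\in\mathbb Z^n$.*

*Proof. Step 1: commutation.* To simplify notation, write the indices $i,i+1$ as $1,2$. Call a function *symmetric* if it is symmetric in these two variables.

By (8), $\sigma_i$ acts as $1$ on symmetric functions, and as $-s$ on symmetric multiples of $z_2-sz_1$. These two spaces span everything, because $1+s$ is invertible. We show that $\mathcal K$ preserves each of them.

We can write $\kappa_n=J\cdot(1-w_1/w_2)\cdot b$, where $J$ is symmetric in $z$ and in $w$, and

$$b=\begin{cases}(1-sz_1/z_2)(1-qz_2/w_1)(1-tw_2/z_1)&\text{(Case H)},\\ (1-sw_2/w_1)(1-qz_2/w_1)(1-sqz_1/w_2)&\text{(Case Q)}.\end{cases}$$

Let $\chi(G)=\big(w_1G(w_1,w_2)-w_2G(w_2,w_1)\big)/(w_1-w_2)$. Symmetrizing in $w$ under the constant term replaces $(1-w_1/w_2)G$ by $\frac12(1-w_1/w_2)(1-w_2/w_1)\chi(G)$. So it suffices that $\chi(b)$ be symmetric in $z$, and that $\chi((w_2-sw_1)b)$ be $z_2-sz_1$ times a function symmetric in $z$.

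In Case H, direct expansion using $s=qt$ gives

$$\chi(b)=(1-sz_1/z_2)(1-sz_2/z_1),$$

$$\chi((w_2-sw_1)b)=(z_2-sz_1)\Big[(1+s)\Big(q+\frac{tw_1w_2}{z_1z_2}\Big)-s(w_1+w_2)\Big(\frac1{z_1}+\frac1{z_2}\Big)\Big].$$

In Case Q it gives

$$\chi(b)=(1+s)\Big(1+\frac{sq^2z_1z_2}{w_1w_2}\Big)-sq(z_1+z_2)\Big(\frac1{w_1}+\frac1{w_2}\Big),$$

$$\chi((w_2-sw_1)b)=(z_2-sz_1)\,\frac{q(w_2-sw_1)(w_1-sw_2)}{w_1w_2}.$$

*Step 2: eigenvalues.* The weight $\varphi(a)$ is invariant under permuting $a$. By Step 1 and Lemma 6, we may assume that $a$ is weakly decreasing, so that $\nu_a=z^a$. We use induction on $n$.

Suppose $a_1\ge0$. Apart from $1/(1-qz_1/w_1)$, every factor of $w^a\kappa_n$ is a power series in $w_1$. So the constant term in $w_1$ is found by deleting that factor and setting $w_1=qz_1$. In both cases, all remaining factors of $\kappa_n$ that involve $z_1$ then cancel. In Case H this uses

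$$1-tw_1/z_j=1-sz_1/z_j.$$

What is left is $(qz_1)^{a_1}$ times the same problem in the last $n-1$ variables.

Otherwise $a_n<0$. In Case Q, $\kappa_n$ is a power series in $1/w_n$, so the constant term vanishes, as required. In Case H, every factor except $1/(1-tw_n/z_n)$ is a power series in $1/w_n$. We delete that factor and set $w_n=z_n/t$. The remaining factors that involve $z_n$ cancel, since $1-qz_i/w_n=1-sz_i/z_n$. What is left is $t^{-a_n}z_n^{a_n}$ times the same problem in the first $n-1$ variables. ∎

### 4.2. Traces

Let $B$ be a polynomial in the $\sigma_i$, $\pi^{\pm1}$ and $s^{\pm1}$. Let it act on the $z$-variables of $\kappa_n$, and put

$$\mathcal S(B)=(B\kappa_n)(z,w)\big|_{w=z}.$$

Modulo any power of the ideal $(q,t)$, the operator $\mathcal K$ has finite rank. Some power of $s$ times $B$ preserves $\mathbb Z[s][z^{\pm1}]$. So $B\mathcal K$ has a trace in $\mathbb Z[[q,t]][s^{-1}]$, which can be computed in either the basis $\{\nu_a\}$ or the monomial basis. Rescaling a basis does not change diagonal entries. Therefore, for any symmetric Laurent polynomial $G$,

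$$\sum_a\varphi(a)\,(GB)_{aa}=\operatorname{Tr}(GB\mathcal K)=\mathrm{CT}\big[G\,\mathcal S(B)\big].\tag{9}$$

Write $F\equiv F'$ when two series have the same symmetrization in the $z_i$. Equivalently, $\mathrm{CT}[GF]=\mathrm{CT}[GF']$ for all symmetric $G$. The product $*$ respects $\equiv$. We need three properties of $\mathcal S$.

- **(T1)** $\mathcal S(\sigma_iB\sigma_i^{-1})\equiv\mathcal S(B)$. This follows from (9), since $\sigma_i$ commutes with $G$ and $\mathcal K$.
- **(T2)** $\mathcal S(B'\otimes B'')=\mathcal S(B')*\mathcal S(B'')$. Indeed, $\kappa_{n'+n''}$ is $\kappa_{n'}\kappa_{n''}$ times the factors with $i\le n'<j$. The product of these factors is symmetric in each group of $z$-variables, so it commutes with $B'\otimes B''$. At $w=z$ it equals $\prod\theta(z_i/z_j)$ in both cases.
- **(T3)** For $n=1$, $\mathcal S(\pi^b)=\frac{1-s}{M}z_1^b$ in both cases.

For a coprime pair $v=(n,m)$, put $\rho_v=s^{(n-1)(m-1)/2}\pi^m$, acting on $\mathcal M_n$.

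**Proposition 12.** *In both cases, $\mathcal S(\rho_v)\equiv\frac{1-s}{M}P_v$.*

*Proof.* We use induction on $n$. The case $n=1$ is (T3).

For $n>1$, write $v=v'+v''$ as in Section 2.1. The straight diagrams $D_{v'}$ and $D_{v''}$ cross exactly once, and $D_{v'}$ is the faster. Let $D_+$ have $D_{v'}$ on top, and let $D_-$ have $D_{v''}$ on top. Their words differ in a single letter, which is $\sigma_i$ in $D_+$ and $s\sigma_i^{-1}$ in $D_-$. All other letters are $\pi$. So (6) gives

$$[D_+]-[D_-]=(1-s)\pi^m.$$

We also have

$$\tfrac12(n-1)(m-1)=\tfrac12(n'-1)(m'-1)+\tfrac12(n''-1)(m''-1)+\tfrac12(n'm''+n''m'-1).$$

Hence Lemma 7, (T1) and (T2) give

$$(1-s)\,\mathcal S(\rho_v)\equiv\mathcal S(\rho_{v'})*\mathcal S(\rho_{v''})-\mathcal S(\rho_{v''})*\mathcal S(\rho_{v'}).$$

By induction, the right side is equivalent to $\big(\frac{1-s}{M}\big)^2MP_v$. Divide by $1-s$. ∎

### 4.3. Proof of Theorem 1

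Apply Lemma 7 repeatedly to $D_f$. The diagrams $D_{v_i}$ and $D_{v_j}$ cross $|n_im_j-n_jm_i|$ times, so this pair contributes the exponent $-\min(n_im_j,n_jm_i)$ of $s$. By (2), $[D_f]$ is conjugate by a product of the $\sigma_i^{\pm1}$ to

$$s^{-\delta}\rho_{v_1}\otimes\cdots\otimes\rho_{v_k}.$$

Let $B=g(z^{-1})[D_f]$. Then (9), (T1), (T2) and Proposition 12 yield, in both cases,

$$\sum_{a\in\mathbb Z^n}\varphi(a)B_{aa}(s)=s^{-\delta}\Big(\frac{1-s}{M}\Big)^k\langle\Psi(q,t),g\rangle.\tag{10}$$

The operator $B$ is a fixed polynomial in the operators (5) and their inverses. So only finitely many distinct Laurent polynomials occur among the $B_{aa}$. It follows that (10) converges absolutely for $q,t\in(0,1)$, and we may evaluate it at any such point with $s=1/L$. By Proposition 10, the left side becomes $\langle Z,g\rangle$.

In Case Q, Proposition 5 gives

$$\mathrm{Quot}(q)=L^\delta(1-q)^{-k}\,\Psi(q,L^{-1}).$$

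In Case H it gives

$$\mathrm{Hilb}(t)=q^{-\delta}(1-t)^{-k}\,\Psi(q,t),\qquad q=(Lt)^{-1}.$$

These identities hold on intervals, and hence as identities of power series. Since $\Psi$ is symmetric in $q$ and $t$, they are the two formulas of Theorem 1. ∎

## 5. Area Vectors and Skeletal Paths

We now specialize to $x=\tau^n$ and $y=\tau^{n+1}$. The exponents $a$ of the lattices $\Lambda_a$ become area vectors, and multiplication by $\tau^{-1}$ becomes the cycling operator $C$. The operator $C$ preserves (V1), (V2) and dinv.

**Theorem 13.** *Formula (1) holds for every $n\ge1$.*

*Proof.* Take $g=h_{n+1}$, so that $B_{aa}(1/L)$ counts the $y$-stable lattices in $U\Lambda_a$. Put $r=(n+1)/n$. By Lemma 9, this count is $|U\Lambda_a|$ times the probability that a uniform element of $y+E_{>r}$ preserves $\Lambda_a$.

That probability is zero unless $y\Lambda_a\subseteq\Lambda_a$, which is equivalent to (V1) and (V2). When these hold, the count is $L^e$, where $e$ is the number of elementary matrices that raise level by an amount in $(0,r]$ and fail to preserve $\Lambda_a$.

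Those that raise level by $1$ or by $r$ preserve $\Lambda_a$. The others are $\mathbf e_i\mapsto\mathbf e_j$ and $\mathbf e_j\mapsto x\mathbf e_i$ for $i<j$. They fail when $a_i<a_j$ and when $a_i>a_j+1$, respectively. Thus $e=\binom n2-\operatorname{dinv}(a)$. Since $\delta=\binom n2$ and $L$ is an arbitrary prime power, $B_{aa}(s)=s^{\operatorname{dinv}(a)-\delta}$ for cyclic $a$.

Put $\psi=\langle\Psi,h_{n+1}\rangle$. The two cases of (10) become

$$\sum_{a\text{ cyclic}}(qt)^{\operatorname{dinv}(a)}q^{a^+}t^{a^-}=\frac{1-qt}{M}\,\psi,\qquad
\sum_{a\text{ cyclic},\ a^-=0}t^{\operatorname{dinv}(a)}q^{a^+}=\frac{\psi}{1-q}.$$

Every cyclic vector with $a^-=0$ is uniquely $C^{-j}$ of a Dyck vector, with $j\ge0$: apply $C$ until the first entry is $0$. So the second identity says $\psi=\mathrm{Cat}_n(q,t)$. ∎

The infinite sum in (1) telescopes. Write $\operatorname{wt}(a)=(qt)^{\operatorname{dinv}(a)}q^{a^+}t^{a^-}$.

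**Corollary 14.** *Summing over vectors that satisfy (V1),*

$$\mathrm{Cat}_n(q,t)=\sum_{a_1\le0\le a_n}\operatorname{wt}(a)\;-\sum_{a_1=1,\ a_n=-1}\operatorname{wt}(a).$$

*Proof.* Applying $C$ lowers $a^+$ by one if $a_1\ge1$, and raises $a^-$ by one otherwise. So along an orbit, the point $(a^+,a^-)$ traces the boundary staircase of a monomial ideal $J\subseteq\mathbb Z[q,t]$. The monomials on the staircase are those in $J$ but not in $qtJ$.

Their sum is $(1-qt)/M$ times the sum of the minimal generators of $J$ minus the sum of the inner corners of the staircase. Generators occur when $a_1\le0\le a_n$. Inner corners occur when $a_1\ge1$ and $a_n\le-1$, which by (V2) forces $a_1=1$ and $a_n=-1$. Now apply (1). ∎

After adding $1$ to each entry, the vectors in the first sum are exactly the area vectors that [1] groups into equivalence classes in the classical case. They include every $k$-skeletal area vector, for every $k$.

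**Example 15.** For $n=2$, the first sum runs over $(0,1)$, $(-1,0)$ and $(0,0)$, with weights $q$, $t$ and $qt$. The second sum has the single term $(1,-1)$, with weight $qt$. The total is $q+t$.

## References

1. S. Backman, C. Charbonneau, N. Loehr, P. Mullins, M. O'Connor, G. Warrington. Skeletal generalizations of Dyck paths, parking functions, and chip-firing games. arXiv:2408.06923.
2. J. Baek, B.-H. Hwang, J. La, H. Yang. An area–dinv bijection for the $(q,t)$-Catalan polynomial. arXiv:2612.06069.
3. M. Baker, S. Norine. Riemann–Roch and Abel–Jacobi theory on a finite graph. *Adv. Math.*, 2007.
4. F. Bergeron, A. Garsia, E. Leven, G. Xin. Compositional $(km,kn)$-shuffle conjectures. *IMRN*, 2016.
5. J. Blasiak, M. Haiman, J. Morse, A. Pun, G. Seelinger. A shuffle theorem for paths under any line. *Forum Math. Pi*, 2023.
6. P. Boixeda Alvarez, T. Hameister, X. Ma. Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case. arXiv:2611.14190.
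7. I. Cherednik. Riemann hypothesis for DAHA superpolynomials and plane curve singularities. *Commun. Number Theory Phys.*, 2018.
8. R. Cori, Y. Le Borgne. On computation of Baker and Norine's rank on complete graphs. *Electron. J. Combin.*, 2016.
9. P. Galashin, T. Lam. Monotone links in DAHA and EHA. arXiv:2307.16794.
10. M. Goresky, R. Kottwitz, R. MacPherson. Purity of equivalued affine Springer fibers. *Represent. Theory*, 2006.
11. E. Gorsky, A. Oblomkov, J. Rasmussen, V. Shende. Torus knots and the rational DAHA. *Duke Math. J.*, 2014.
12. J. Haglund. *The $q,t$-Catalan Numbers and the Space of Diagonal Harmonics.* AMS, 2008.
13. T. Haines, R. Kottwitz, A. Prasad. Iwahori–Hecke algebras. *J. Ramanujan Math. Soc.*, 2010.
14. G. Hawkes. A combinatorial proof of area and dinv symmetry on Dyck paths. arXiv:2611.40274.
15. M. Hogancamp, A. Mellit. Torus link homology. arXiv:1909.00418.
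16. N. Katz. Appendix to T. Hausel and F. Rodriguez-Villegas, Mixed Hodge polynomials of character varieties. *Invent. Math.*, 2008.
17. D. Kim, J. Oh. Shuffle theorem for torus link homology. arXiv:2602.06338.
18. O. Kivinen, M.-T. Trinh. The Hilb-vs-Quot conjecture. arXiv:2310.19633.
19. I. G. Macdonald. *Symmetric Functions and Hall Polynomials*, 2nd ed. Oxford, 1995.
20. D. Maulik. Stable pairs and the HOMFLY polynomial. *Invent. Math.*, 2016.
21. A. Mellit. Homology of torus knots. *Geom. Topol.*, 2022.
22. H. Morton, P. Samuelson. The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra. *Duke Math. J.*, 2017.
23. A. Oblomkov, J. Rasmussen, V. Shende. The Hilbert scheme of a plane curve singularity and the HOMFLY homology of its link. *Geom. Topol.*, 2018.
24. A. Oblomkov, Z. Yun. Geometric representations of graded and rational Cherednik algebras. *Adv. Math.*, 2016.
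25. A. Wilson. A symmetric function lift of torus link homology. *Combin. Theory*, 2023.
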